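# The Burnside problem for measure-preserving homeomorphisms of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guelman and Liousse proved that a finitely generated periodic group of homeomorphisms of the 2-torus preserving a probability measure is finite. We prove this for every compact connected surface, provided the measure is not carried by one or two points. The essential new case is the sphere, where we assume neither smoothness nor bounded exponent. We also show that the statement fails in higher dimensions: free Burnside groups of large odd exponent act faithfully on $S^5$.

## 1. Introduction

A group is *periodic* if all its elements have finite order. A question attributed to Farb and Ghys asks whether every finitely generated periodic group of homeomorphisms of a compact connected manifold is finite (see [HKR, §1]). Such a group was known to be finite in the following cases.

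* It acts on $\mathbb T^2$ and preserves a probability measure (Guelman–Liousse [GL1]). Hurtado, Kocsard and Rodríguez-Hertz extended this to $\mathbb T^d$ [HKR].
* It acts on a compact surface other than the sphere, projective plane, torus and Klein bottle ([GL2]; see [Seo] for non-orientable surfaces).
* It acts by $C^1$ diffeomorphisms with a finite orbit [GL2].
* It acts on $S^2$ by area-preserving **$C^\infty$ diffeomorphisms** and has **bounded exponent** [HKR].
* It acts on $S^2$, has **bounded exponent**, and either is a 2-group or preserves area and contains an element of even order (Conejeros [Co]).

Our main result removes all the additional hypotheses from the area-preserving theorems on the sphere. It also replaces area by any measure without atoms, which may for instance be carried by a Cantor set.

**Theorem 1.** *Let $\mu$ be a non-atomic Borel probability measure on $S^2$. Every countable periodic group of orientation-preserving homeomorphisms preserving $\mu$ embeds in $\mathrm{PGL}_2(\mathbb C)$. Every finitely generated periodic group of homeomorphisms preserving $\mu$ is finite and topologically conjugate to a subgroup of $\mathrm O(3)$.*

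This extends the theorem of [GL1] to all compact surfaces.

**Theorem 2.** *Let $G$ be a finitely generated periodic group of homeomorphisms of a compact connected surface $\Sigma$, preserving a Borel probability measure $\mu$. If $\Sigma=S^2$, assume that $\operatorname{supp}\mu$ has at least three points. If $\Sigma=\mathbb{RP}^2$, assume that it has at least two. Then $G$ is finite.*

*If $G$ consists of $C^1$ diffeomorphisms, no assumption on the support is needed. In particular, every finitely generated amenable periodic group of $C^1$ diffeomorphisms of $\Sigma$ is finite.*

The restriction on the dimension cannot be dropped. The next result answers the Farb–Ghys question for homeomorphisms negatively. The positive answer is stated as a conjecture in [Seo].

**Theorem 3.** *Let $m\ge2$ and let $n$ be odd and sufficiently large. The infinite free Burnside group $B(m,n)$ acts faithfully by homeomorphisms on $S^d$ for every $d\ge5$. For $d\ge6$ the action can be chosen to preserve a non-atomic probability measure.*

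We do not settle the case of surface groups with no invariant measure, nor that of groups of homeomorphisms of $S^2$ with an orbit of size at most two.

**Method.** We approximate $\mu$ by $N$ points and apply the Burau representation at $q=e^{6\pi i/N}$. It preserves a Hermitian form of signature $(2,N-4)$, so the positive index does not depend on $N$. Estimates uniform in $N$ let us pass to a limit. This gives a projective representation on a Hilbert space, preserving a form of positive index two. Periodicity then lets us extract a two-dimensional representation.

The invariant form is classical [Sq, DM, Th, Mc]. The use of braids and their signatures to study area-preserving maps goes back to Gambaudo and Ghys [GG]. Approximation by permutations is in the spirit of Lax [La].

Besides basic facts about braids [Bi], we use the following results.

* **(F1)** A finite-order element of $\mathrm{Homeo}_+(S^2)$ is conjugate to a rotation. A finite subgroup of $\mathrm{Homeo}(S^2)$ is conjugate into $\mathrm O(3)$ (Kerékjártó, Eilenberg; see [Ko]).
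* **(F2)** $\mathrm{Homeo}_+(S^2)$ is path-connected (Kneser). For every finite open cover $U_1,\dots,U_l$ of $S^2$, every homeomorphism close enough to the identity is a product $k_l\cdots k_1$ with $k_i$ compactly supported in $U_i$ (Edwards–Kirby; see [Ma, Proposition 2.3]).
* **(F3)** A finitely generated periodic subgroup of $\mathrm{GL}_d(\mathbb C)$ is finite (Schur).

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. The *ultraproduct* of Hilbert spaces $V_n$ is the Hilbert space of bounded sequences $(x_n)$, modulo those with $\lim_\omega\|x_n\|=0$. Bounded sequences of operators act on it.

## 2. Hermitian forms of finite positive index

A *$\Pi_p$-space*, or Pontryagin space, is a complex Hilbert space $V$ with a distinguished subspace $P$ of finite dimension $p$. Let $\Pi$ be the orthogonal projection onto $P$, and put
$$J=2\Pi-1,\qquad [x,y]=(Jx,y).$$
The words *positive*, *negative* and *isotropic* refer to the form $[\,,]$; an isotropic subspace is one on which the form vanishes identically. The largest dimension of a positive definite subspace, called the *positive index*, is $p$.

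Let $U(V)$ be the group of bounded invertible operators preserving the form, and write $B^\#=JB^*J$. For $T\in U(V)$ we have $T^{-1}=T^\#$, hence $\|T^{-1}\|=\|T\|$. Define
$$\delta(T)=\min_{|\lambda|=1}\|(T-\lambda)\Pi\|.$$
For $S,T\in U(V)$,
$$\|T\|\le2(1+\delta(T)),\qquad \delta(ST)\le\delta(S)+\|S\|\delta(T),\qquad \delta(T^{-1})\le\|T\|\delta(T).\tag{1}$$
The last two inequalities are immediate. The first follows from
$$\|T^{-1}x\|^2=2\|\Pi T^{-1}x\|^2-[x,x]\le(2\|T\Pi\|^2+1)\|x\|^2 .$$

Suppose that some positive power of $T\in U(V)$ is a scalar. Then $V$ is the direct sum of finitely many eigenspaces $V_\lambda$, with $|\lambda|=1$, and these are mutually orthogonal for $[\,,]$. Their positive indices $p_\lambda$ therefore add up to $p$. The *positive spectrum* of $T$ is the multiset in which $\lambda$ has multiplicity $p_\lambda$.

**Proposition 4.** *Let $V$ be a $\Pi_p$-space. Let $\Gamma\le U(V)$ be a group in which every element has a scalar positive power. Then there is a homomorphism $\rho:\Gamma\to\mathrm{GL}_p(\mathbb C)$ such that the eigenvalues of $\rho(\gamma)$ form the positive spectrum of $\gamma$, and $\rho(\lambda)=\lambda$ for every scalar $\lambda\in\Gamma$.*

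*Proof.* We use induction on $p$, the case $p=0$ being trivial.

*Case 1: $\Gamma$ is bounded.* This case is known [OST], and we include a short proof. The group acts by conjugation, with uniformly bounded norms, on the Hilbert–Schmidt operators. By the Ryll-Nardzewski theorem it fixes a point $A$ in the closed convex hull of the operators $\gamma\Pi\gamma^{-1}$. Since
$$[(2\gamma\Pi\gamma^{-1}-1)x,x]=\|\gamma^{-1}x\|^2,$$
the formula $(x,y)_A=[(2A-1)x,y]$ defines a $\Gamma$-invariant inner product equivalent to the original one.

Write $[x,y]=(Sx,y)_A$. Then $S$ is self-adjoint for $(\,,)_A$ and commutes with $\Gamma$. Its spectral subspace $E$ for $(0,\infty)$ is invariant and positive definite, and has a non-positive complement. Hence $\dim E=p$. Put $\rho(\gamma)=\gamma|_E$. The multiplicity of $\lambda$ in $\rho(\gamma)$ is at most $p_\lambda$. Both families of numbers add up to $p$, so they are equal.

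*Case 2: there are $\gamma_n\in\Gamma$ with $\|\gamma_n\|\to\infty$.* Let $\Gamma$ act diagonally on the ultrapower $\widehat V$. This is a $\Pi_p$-space containing $V$, so positive spectra do not change. We shall find a nonzero invariant isotropic subspace of $\widehat V$.

The sequence $\gamma_n/\|\gamma_n\|$ defines an operator $A$ of norm one. The operator $\gamma_n$ preserves the Hilbert norm on $P^\perp\cap\gamma_n^{-1}P^\perp$, a subspace of codimension at most $2p$. Hence $A$ has finite rank. Its adjoint $A^\#$ is represented by $\gamma_n^{-1}/\|\gamma_n\|$.

Let $\mathcal S$ be the set of finite products of elements of $\Gamma\cup\{A,A^\#\}$ in which $A$ or $A^\#$ occurs. Each $B\in\mathcal S$ has finite rank. It is represented by a bounded sequence $B_n=t_n\beta_n$ with $\beta_n\in\Gamma$ and $t_n\to0$. In particular, the spectral radius of $B_n$ tends to zero.

*Every $B\in\mathcal S$ is nilpotent.* Otherwise $B$ has an eigenvalue $\lambda\ne0$. Choose a closed disc $\Delta$ centred at $\lambda$, not containing $0$, with no eigenvalue of $B$ on its boundary. For large $n$ the resolvent $(z-B_n)^{-1}$ is holomorphic near $\Delta$, and its norm at $\lambda$ tends to infinity along $\omega$. By the maximum principle there are $z_n\in\partial\Delta$ and unit vectors $w_n$ with $\lim_\omega\|(z_n-B_n)w_n\|=0$. Then $\lim_\omega z_n\in\partial\Delta$ is an eigenvalue of $B$, a contradiction.

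We now use a minimal-rank argument, familiar from the theory of operator semigroups [RR]. Let $B\in\mathcal S$ have minimal nonzero rank. Then
$$B\gamma B=0\quad\text{for all }\gamma\in\Gamma.\tag{2}$$
Indeed, otherwise the nilpotent operator $B\gamma$ would map $\operatorname{ran}B$ onto itself.

If $B^\#\gamma B=0$ for all $\gamma\in\Gamma$, then the span of $\Gamma\operatorname{ran}B$ is isotropic. If not, choose $K=B^\#\gamma_0B\ne0$ with $\gamma_0\in\Gamma$. By minimality of the rank,
$$\operatorname{ran}K=\operatorname{ran}B^\#=\operatorname{ran}K^\#.$$
Applying (2) to $K$ gives $[\gamma Kx,K^\#y]=0$ for all $\gamma,x,y$. So the span of $\Gamma\operatorname{ran}K$ is isotropic.

In both cases we obtain a nonzero invariant isotropic subspace $W$. Its dimension $d$ is at most $p$, because $\Pi$ is injective on it. Let $W^\circ$ be its orthogonal for $[\,,]$. The Hilbert orthogonal complement $V'$ of $W\oplus JW$ is $J$-invariant and is a $\Pi_{p-d}$-space. Also $W^\circ=W\oplus V'$. Thus $\Gamma$ acts on $W^\circ/W\cong V'$, preserving the form, and induction gives a representation $\rho'$ of dimension $p-d$.

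For $\gamma\in\Gamma$, put $W_\lambda=W\cap\widehat V_\lambda$. The $\lambda$-eigenspace of $\gamma$ on $W^\circ/W$ is $(W_\lambda^\circ\cap\widehat V_\lambda)/W_\lambda$. Since $\widehat V_\lambda$ is nondegenerate, this quotient has positive index $p_\lambda-\dim W_\lambda$. Hence $\rho(\gamma)=\gamma|_W\oplus\rho'(\gamma)$ has the required properties. ∎

## 3. The Burau representation at $q=e^{6\pi i/N}$

Identify $S^2$ with $\mathbb C\cup\{\infty\}$. Let $N\ge7$, $q^{1/2}=e^{3\pi i/N}$ and $q=e^{6\pi i/N}$. Write $r_u(z)=u+q(z-u)$ for the rotation with centre $u\in\mathbb C$.

Let $X\subset S^2$ have $N$ points. Since $q^N=1$, there is a character $\chi$ of $\pi_1(S^2\setminus X)$ taking the value $q$ on each positive loop around a single puncture. Let
$$H_X=H^1(\pi_1(S^2\setminus X);\mathbb C_\chi).$$
Equivalently, $H_X$ is the space of homomorphisms $\pi_1(S^2\setminus X)\to\mathrm{Aff}(\mathbb C)$ with linear part $\chi$, modulo conjugation by translations. Inner automorphisms act on $H_X$ by powers of $q$. So each $h\in\mathrm{Homeo}_+(S^2)$ induces an isomorphism $H_X\to H_{hX}$, well defined up to a scalar of modulus one.

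### Coordinates

Call $X$ *generic* if $X\subset\mathbb C$ and its points have distinct *heights* (imaginary parts). Number the points by increasing height. Horizontal segments coming from the far left give standard generators $\gamma_1,\dots,\gamma_N$. Composing loops from right to left, the single relation is $\gamma_N\cdots\gamma_1=1$.

An element of $H_X$ is given by $\gamma_j\mapsto r_{u_j}$. The relation becomes $\sum_jq^{-j}u_j=0$, and conjugation by a translation adds a constant to $u$.

Give $\mathbb C^{\mathbb Z/N}$ the norm $|u|_2^2=\frac1N\sum_j|u_j|^2$. The vectors $e_k=(e^{2\pi ijk/N})_j$ form an orthonormal basis. We have identified $H_X$ with
$$V_N=\operatorname{span}\{e_k:k\ne3\}/\mathbb Ce_0 .$$
If $X$ and $hX$ are generic, we obtain an operator $T(h,X)$ on $V_N$. Up to scalars of modulus one,
$$T(h'h,X)=T(h',hX)\,T(h,X).$$
For fixed $X$, the operator $T(h,X)$ is locally constant in $h$. Indeed, a small perturbation of $h$ does not change the words expressing the loops $h(\gamma_j)$ in the standard generators.

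A *motion* is a path of $N$-point configurations. It extends to an ambient isotopy. If its endpoints are generic, it therefore defines an operator, which depends only on the homotopy class of the motion. During a motion in $\mathbb C$, the coordinates stay constant as long as the heights remain distinct. When the points numbered $j$ and $j+1$ exchange heights, the coordinates change by the half-twist
$$\sigma_j:(u_j,u_{j+1})\longmapsto\bigl(r_{u_j}^{-1}(u_{j+1}),\,u_j\bigr)\tag{3}$$
or by its inverse $(u_j,u_{j+1})\mapsto(u_{j+1},r_{u_{j+1}}(u_j))$. Half-twists generate the mapping class group of the punctured sphere. So every $T(h,X)$ is, up to a scalar of modulus one, a product of the operators $\sigma_j^{\pm1}$ with $1\le j<N$.

### The Hermitian form

Put $(Dv)_j=(v_j-qv_{j-1})/(1-q)$. Then $De_k=d_ke_k$, where
$$|d_k|=\frac{|\sin(\pi(3-k)/N)|}{\sin(3\pi/N)} .$$
Thus $D$ identifies $\mathbb C^{\mathbb Z/N}/\langle e_0,e_3\rangle$ with $V_N$. The operator
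$$(Lv)_j=q^{1/2}v_{j-1}-(q^{1/2}+q^{-1/2})v_j+q^{-1/2}v_{j+1}$$
has eigenvalue $4\sin(\pi k/N)\sin(\pi(3-k)/N)$ on $e_k$. Hence
$$[Dv,Dw]=N\sum_j(Lv)_j\overline{w_j}$$
is a well-defined Hermitian form on $V_N$. The vectors $e_k$ with $k\ne0,3$ are orthogonal for it, and
$$[e_k,e_k]=4N^2\sin^2(3\pi/N)\,\frac{\sin(\pi k/N)}{\sin(\pi(3-k)/N)} .$$
These numbers are positive for $k=1,2$ and negative for $4\le k\le N-1$. Their absolute values lie between two positive absolute constants. This is because the distances from $k$ and from $k-3$ to $N\mathbb Z$ are positive integers differing by at most $3$.

Make $V_N$ a $\Pi_2$-space with this form by setting
$$P=\langle e_1,e_2\rangle,\qquad \Bigl\|\sum_{k\neq 0,3} c_ke_k\Bigr\|^2=\sum_{k\neq 0,3}|[e_k,e_k]|\,|c_k|^2 .$$
Then $\|u\|$ is comparable to $|u-\operatorname{mean}(u)|_2$, **uniformly in $N$**.

To check that the form is invariant, let $b_j$ be the image under $D$ of the $j$-th coordinate vector. Direct computation gives
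$$[u,b_j]=Nq^{-1/2}(1-q)(u_{j+1}-u_j),\qquad \sigma_ju=u+q^{-1}(1-q)(u_{j+1}-u_j)\,b_j .\tag{4}$$
In particular, $[b_j,b_j]=-2N\cos(3\pi/N)\ne0$ and $\sigma_jb_j=-q^{-1}b_j$. Moreover, $\sigma_j$ fixes every vector orthogonal to $b_j$ for $[\,,]$. So $\sigma_j$ preserves the form, and $T(h,X)\in U(V_N)$.

**Lemma 5.** *Let $g\in\mathrm{Homeo}_+(S^2)$ have order $p\ge2$. Suppose that $\langle g\rangle$ preserves a generic set $X$ and acts freely on it. After multiplication by a scalar of modulus one, $T(g,X)$ satisfies $T(g,X)^p=1$, and its positive spectrum consists of two distinct numbers.*

*Proof.* By (F1), $g$ is conjugate to a rotation $z\mapsto e^{2\pi ia/p}z$ with $\gcd(a,p)=1$. We may arrange that the conjugacy preserves orientation and takes $X$ to the set of $N$-th roots of unity. To do so, move the image of $X$ in the quotient sphere by an isotopy fixing the two branch points, and lift this isotopy.

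Use the generators given by the radii from $0$. An orientation-preserving homeomorphism carries this system to a standard one. So the resulting coordinates differ from the standard coordinates by an element of $U(V_N)$.

The rotation shifts these generators cyclically by $Na/p$. It therefore multiplies $e_k$ by $\zeta^k$, where $\zeta$ is a primitive $p$-th root of unity. Its positive spectrum is $\{\zeta,\zeta^2\}$. ∎

## 4. Estimates uniform in the number of points

In this section $C$ denotes absolute constants, which may change from line to line, and $\varepsilon_0>0$ is a sufficiently small absolute constant. In Lemmas 6–8 we assume $1/N\le\varepsilon\le\varepsilon_0$.

**Lemma 6.** *Partition $\{1,\dots,N\}$ into intervals, called blocks, with at most $\varepsilon N$ elements each. Let $I$ be the set of $j<N$ such that $j$ and $j+1$ lie in the same block. Every product $\beta$ of operators $\sigma_j^{\pm1}$ with $j\in I$ satisfies $\delta(\beta)\le C\varepsilon$.*

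*Proof.* Let $E=\operatorname{span}\{b_j:j\in I\}\subset V_N$. An element of $E$ is represented by $u=Dv$, where $v$ vanishes at the last index of each block, including $N\equiv0$. Since $v_j=qv_{j-1}+(1-q)u_j$, we have
$$|v_j|\le\frac{6\pi}N\sum_{i\in B}|u_i|$$
for $j$ in a block $B$. Cauchy–Schwarz gives $|v|_2\le6\pi\varepsilon|u|_2$.

As $|d_k|\le1$ for $k=0,1,2$, the coefficients of $u$ on $e_0,e_1,e_2$ have modulus at most $6\pi\varepsilon|u|_2$. For small $\varepsilon_0$ it follows that $|u|_2\le C\|u\|$, and then that
$$\|\Pi u\|\le C\varepsilon\|u\|,\qquad -[u,u]\ge\tfrac12\|u\|^2\qquad(u\in E).$$

Thus $E$ is negative definite, and $V_N=E\oplus E^\circ$, where $E^\circ$ is the orthogonal of $E$ for $[\,,]$. Let $\xi\in P$ be a unit vector and let $\xi_E$ be its component in $E$. Then
$$\tfrac12\|\xi_E\|^2\le|[\xi_E,\xi_E]|=|[\xi,\xi_E]|\le C\varepsilon\|\xi_E\|,$$
so $\|\xi_E\|\le C\varepsilon$.

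By (4), $\beta$ preserves $E$ and fixes $E^\circ$ pointwise. Hence $\beta\xi-\xi=\beta\xi_E-\xi_E$. Finally, $\|\beta\xi_E\|^2\le2|[\xi_E,\xi_E]|\le2\|\xi_E\|^2$. ∎

**Lemma 7.** *Consider a motion in $\mathbb C$ between generic configurations, in which only a set $Z$ of at most $\varepsilon N$ points moves. Suppose that at any time at most one pair of points has equal heights, and that each pair has equal heights at most six times. Then the operator $T$ of the motion satisfies $\delta(T)\le C\sqrt\varepsilon$.*

*Proof.* Represent a unit vector of $P$ by $u=c_1e_1+c_2e_2$. There is an absolute constant $C_1$ such that
$$|u_j|\le C_1,\qquad |u_i-u_j|\le C_1|i-j|/N.$$
Regard $u_j$ as a label carried by the $j$-th point. By (3), when two points exchange heights, one keeps its label $w$, while the label $z$ of the other becomes $r_w^{\pm1}(z)$. We have
$$|r_w^{\pm1}(z)|\le|z|+\frac{6\pi}N|w|,\qquad |r_w^{\pm1}(z)-z|\le\frac{6\pi}N(|z|+|w|).$$

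Let $A$ be the largest modulus of a label carried at any time by a point outside $Z$. Let $B$ be the corresponding maximum for points of $Z$. Two points outside $Z$ never exchange heights. Counting exchanges gives
$$A\le C_1+36\pi\varepsilon B,\qquad B\le C_1+36\pi A+36\pi\varepsilon B.$$
For small $\varepsilon_0$ these inequalities imply $A,B\le C$.

The label of a point outside $Z$ therefore changes in total by at most $C\varepsilon$. Its position in the height order changes by at most $\varepsilon N$. So the final vector $u'$ satisfies $|u'_j-u_j|\le C\varepsilon$ for all but at most $\varepsilon N$ indices, and $|u'_j-u_j|\le C$ for the remaining ones. Hence $\|u'-u\|\le C|u'-u|_2\le C\sqrt\varepsilon$. ∎

By a *round disc* we mean an open Euclidean disc in $\mathbb C$, or a set $\{|z|>R\}\cup\{\infty\}$ with $R>0$.

**Lemma 8.** *Let $k$ be a homeomorphism compactly supported in an open set $U$, and let $X$ and $kX$ be generic. Suppose that one of the following holds.*

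1. *$U$ is a finite union of open rectangles $I'_j\times I_j$, where the horizontal strips $\mathbb R\times I_j$ are disjoint and each contains at most $\varepsilon N$ points of $X$.*
2. *$U$ is a round disc containing at most $\varepsilon N$ points of $X$.*

*Then $\delta(T(k,X))\le C\sqrt\varepsilon$.*

*Proof.* By the Alexander trick, $k$ is isotopic to the identity with support in $U$. So $T(k,X)$ is the operator of a motion of $Z=X\cap U$ inside $U$. In case 1 this motion braids only points of the same strip, and Lemma 6 applies.

For case 2, recall that an inclusion of open topological discs induces an isomorphism of their braid groups. Consequently, a motion in the larger disc with endpoints in the smaller one is homotopic to a motion in the smaller one. Define an open topological disc $\Omega\subset\mathbb C$ as follows.

* If $U\subset\mathbb C$, let $\Omega$ be the union of $U$ and a thin vertical half-strip that rises from inside $U$ and misses $X\setminus Z$.
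* If $U=\{|z|>R\}\cup\{\infty\}$, let $\Omega$ be the part of $U\cap\mathbb C$ outside a ray from $0$. Choose the ray to point into the lower half-plane and to miss $Z\cup kZ$.

In both cases $\Omega$ misses $X\setminus Z$, and $T(k,X)$ is the operator of a motion of $Z$ inside $\Omega$.

There is a small Euclidean disc $\Omega_0\subset\Omega$, higher than every point of $X\cup kX$, to which each point of $Z\cup kZ$ can be joined in $\Omega$ by at most three segments. In the first case, go to the half-strip and then up. In the second, go radially to a very large circle. Then follow two chords, each subtending less than a right angle, to the point opposite the deleted ray.

Move the points of $Z$ into $\Omega_0$ one at a time along such paths, with vertices in general position. This motion satisfies the hypotheses of Lemma 7. Call its operator $T_1$. Define $T_2$ in the same way, starting from $kZ$. Then
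$$T(k,X)=T_2^{-1}\beta T_1,$$
where $\beta$ comes from a motion in $\Omega$ with endpoints in $\Omega_0$. That motion is homotopic to one in $\Omega_0$, which braids only the $|Z|$ highest points. Lemmas 6 and 7, together with (1), finish the proof. ∎

For a finite set $X$, let $\mu_X$ be the uniform probability measure on $X$.

**Proposition 9.** *Let $\mu$ be a non-atomic probability measure on $S^2$ giving mass zero to every horizontal line. Let $X_n$ be generic sets with $\mu_{X_n}\to\mu$ weakly. Let $h_n\to h$ in $\mathrm{Homeo}_+(S^2)$, with $h_nX_n=X_n$. Then:*

1. *if $h=\mathrm{id}$, then $\delta(T(h_n,X_n))\to0$;*
2. *for any $h$, the norms $\|T(h_n,X_n)\|$ are bounded.*

*Proof.* Put $N_n=|X_n|$. Since $\mu$ has no atoms, $N_n\to\infty$.

We shall factor $h_n$ into maps supported in sets of the kind in Lemma 8. We may assume that all intermediate configurations are generic. Indeed, we can perturb the factors successively inside these open sets, by amounts as small as we like. By local constancy this does not change the operator of the product.

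*Proof of 1.* Fix $0<\varepsilon\le\varepsilon_0/6$. Choose $R$ so that the closure of $U_0=\{|z|>R\}\cup\{\infty\}$ has measure less than $\varepsilon$. Cover $[-R,R]$ by bounded open intervals $I_1,\dots,I_l$ such that
$$I_i\cap I_j=\emptyset\ \text{ if }|i-j|\ge2,\qquad \mu(\mathbb R\times\overline{I_j})<\varepsilon .$$
Let $U_1$ be the union of the rectangles $(-2R,2R)\times I_j$ with $j$ odd, and $U_2$ the union of those with $j$ even. The sets $U_0,U_1,U_2$ cover $S^2$. By (F2), for large $n$ we have $h_n=k_2k_1k_0$, with $k_i$ compactly supported in $U_i$.

For large $n$, the set $X_n$ has at most $\varepsilon N_n$ points in $U_0$ and in each strip. Then $k_0X_n$ has at most $2\varepsilon N_n$ points in each strip, and $k_1k_0X_n$ has at most $6\varepsilon N_n$. Lemma 8 and (1) give $\delta(T(h_n,X_n))\le C\sqrt\varepsilon$. Now let $\varepsilon\to0$.

*Proof of 2.* There is an absolute constant $c$ with the following property. For every $s>0$, the sphere has a finite cover by round discs of spherical diameter less than $s$, which splits into $c$ families of pairwise disjoint discs. To obtain one, take balls centred at the points of a fine separated net, and replace those near $\infty$ by one ball centred at $\infty$.

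Choose a path $(f_t)_{0\le t\le1}$ from $\mathrm{id}$ to $h$. The maps $f_t^{-1}$ are equicontinuous and $\mu$ has no atoms. So we can fix $s$ such that
$$\mu(f_t^{-1}K)<\varepsilon_0$$
for every $t$ and every closed set $K$ of diameter at most $(2c+3)s$.

Take a cover as above, ordered family by family, and let $\mathcal O$ be the neighbourhood of the identity given by (F2). Choose $0=t_0<\dots<t_l=1$ with $f_{t_i}f_{t_{i-1}}^{-1}\in\mathcal O$. For large $n$, also $h_nh^{-1}\in\mathcal O$.

Fragmenting these $l+1$ maps writes $h_n$ as a product of maps, each supported in one disc of the cover. The number of factors is independent of $n$. The factors belonging to one family together move points by less than $s$. So every partial product is within $(c+1)s$ of some $f_{t_i}$, even after the small perturbations.

By weak convergence, for large $n$ every intermediate configuration has at most $\varepsilon_0N_n$ points in each disc of the cover. By Lemma 8 and (1), the operator of each factor has norm at most $C$. ∎

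## 5. Proof of Theorem 1

Let $G\le\mathrm{Homeo}_+(S^2)$ be a countable periodic group preserving the non-atomic probability measure $\mu$. Distinct lines meet in a null set, so only countably many lines have positive measure. After conjugating by a rotation of $\mathbb C$, we may assume that every horizontal line has measure zero.

**Lemma 10.** *There are generic sets $X_n$ with $\mu_{X_n}\to\mu$ and the following property. For each $g\in G$ and all large $n$, there is a conjugate $g_n$ of $g$ such that $\langle g_n\rangle$ preserves $X_n$ and acts freely on it. Moreover, $g_n\to g$ uniformly.*

*Proof.* Fix a finite set $\Phi\subset G$ containing the identity, a number $\eta>0$, and a finite Borel partition $(B_i)$ of $S^2$ into sets of diameter less than $\eta$. For $g\in\Phi$ of order $p$ and $I=(i_0,\dots,i_{p-1})$, put
$$B_I^g=\bigcap_{k=0}^{p-1}g^{-k}B_{i_k}.$$
By invariance of $\mu$, the numbers $m_i=\mu(B_i)$ and $m_I^g=\mu(B_I^g)/p$ satisfy
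$$\sum_im_i=1,\qquad m_i=\sum_I\#\{k:i_k=i\}\,m_I^g\qquad(g\in\Phi).$$
This is a finite linear system with integer coefficients. It therefore has nonnegative rational solutions $(\tilde m_i,\tilde m_I^g)$ arbitrarily close to the given one and with the same zero entries. Choose one with $\sum_i|\tilde m_i-m_i|<\eta$, and let $N\ge7$ be a common denominator.

Fix $g\in\Phi$. For each $I$, choose $N\tilde m_I^g$ points of $B_I^g$, so that all the chosen points lie in distinct free $\langle g\rangle$-orbits. This is possible because sets of positive measure are uncountable, while by (F1) at most two points have non-free orbits. The union $X^g$ of these orbits has exactly $N\tilde m_i$ points in $B_i$.

Let $X$ be a generic perturbation of $X^{\mathrm{id}}$ by less than $\eta$. There is a bijection $X\to X^g$ moving each point by less than $2\eta$. It extends to an orientation-preserving homeomorphism $k_g$ with the same bound, by the following standard argument (compare [NS]). Join corresponding points by smooth paths, parametrized by $[0,1]$, with speed less than $2\eta$. By general position their graphs in $S^2\times[0,1]$ may be taken disjoint. Using bump functions, extend their velocities to a time-dependent vector field of norm less than $2\eta$. Let $k_g$ be its time-one map.

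The map $k_g^{-1}gk_g$ preserves $X$ and generates a group acting freely on it. The lemma follows by letting $\Phi$ exhaust $G$ and $\eta$ tend to $0$. ∎

**The limit representation.** Let $V$ be the ultraproduct of the spaces $V_{|X_n|}$. It is a $\Pi_2$-space, whose distinguished plane $P$ is the ultraproduct of the distinguished planes.

For $g\ne\mathrm{id}$, let $T_n(g)$ be $T(g_n,X_n)$, normalized as in Lemma 5. By Proposition 9(2) this sequence is bounded, and so is the sequence of inverses. It therefore defines an element $\tau(g)\in U(V)$. Let $F$ be the free group on the set $G\setminus\{\mathrm{id}\}$. Extend $\tau$ to a homomorphism $F\to U(V)$, and let $R$ be the kernel of $F\to G$.

Let $W$ be the closed linear span of $\tau(F)P$. It is invariant and contains $P$, so it is a $\Pi_2$-space.

**Relations act on $W$ by scalars.** Let $r\in R$. Substituting $g_n$ for each letter $g$ of $r$ gives homeomorphisms $r_n$ that preserve $X_n$ and converge to the identity. By Proposition 9(1), $\tau(r)$ acts on $P$ as a scalar $\lambda(r)$ of modulus one.

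It follows that, for $w\in F$, the operator $\tau(r)$ acts on $\tau(w)P$ as $\lambda(w^{-1}rw)$. The planes $P$ and $\tau(w)P$ are not orthogonal for $[\,,]$, since $\tau(w)P$ is positive and the orthogonal of $P$ is negative. As $\tau(r)$ preserves the form, $\lambda(w^{-1}rw)=\lambda(r)$. Hence $\tau(r)|_W=\lambda(r)$.

**Reduction to dimension two.** Since $G$ is periodic, every element of $\tau(F)|_W$ has a scalar positive power. Proposition 4 gives a homomorphism $F\to\mathrm{GL}_2(\mathbb C)$ sending $R$ to scalars. It descends to a homomorphism
$$\varphi:G\to\mathrm{PGL}_2(\mathbb C).$$

**Injectivity.** Suppose that $g\in\ker\varphi$ has order $p\ge2$. Then the positive spectrum of $\tau(g)|_W$ is $\{\lambda,\lambda\}$ for some $\lambda$ with $\lambda^p=1$. So there are two $\lambda$-eigenvectors of $\tau(g)$ whose Gram matrix for $[\,,]$ is positive definite.

Apply the uniformly bounded projections
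$$\frac1p\sum_{j=0}^{p-1}\lambda^{-j}T_n(g)^j$$
to sequences representing these two vectors. The new sequences represent the same vectors. Hence, for $\omega$-almost every $n$, the $\lambda$-eigenspace of $T_n(g)$ contains a positive definite plane. This contradicts Lemma 5, so $\varphi$ is injective.

Finally, consider a finitely generated periodic group of homeomorphisms preserving $\mu$. Its orientation-preserving subgroup has index at most two and is finitely generated. This subgroup embeds in $\mathrm{PGL}_2(\mathbb C)$, which embeds in $\mathrm{GL}_3(\mathbb C)$, so it is finite by (F3). The whole group is therefore finite, and (F1) gives the conjugacy into $\mathrm O(3)$. ∎

## 6. Proof of Theorem 2

Suppose first that $\Sigma=S^2$. The non-atomic part of $\mu$ is invariant. If it is nonzero, normalize it and apply Theorem 1.

Otherwise $\mu$ has at least three atoms. For small $c>0$, the atoms of mass at least $c$ form a finite invariant set with at least three points. The orientation-preserving elements fixing this set pointwise form a subgroup of finite index. This subgroup is trivial by (F1).

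For the torus the statement is [GL1, Theorem 1]. For the remaining compact orientable surfaces it is proved in [GL2], with no assumption on measures.

If $\Sigma$ is non-orientable, each homeomorphism has a unique orientation-preserving lift to the orientation double cover. This gives a faithful action of $G$ on the cover, preserving the lifted probability measure. When $\Sigma=\mathbb{RP}^2$, the support of the lifted measure has at least four points. So the orientable case applies.

In the excluded cases, $G$ has a finite orbit. If $G$ consists of $C^1$ diffeomorphisms, it is then finite by [GL2, Theorem 3]. Finally, an amenable group acting on a compact space preserves a probability measure. ∎

## 7. Proof of Theorem 3

Write $G=B(m,n)=F/R$, where $F$ is free of rank $m$. We use two published results.

* **Ol'shanskii** [Ol, §§18–19 and §§31–32]. For large odd $n$, the group $G$ is infinite and has an aspherical presentation with relators $A_1^n,A_2^n,\dots$, where each $A_i$ has order $n$ in $G$. Its relation module is described by the isomorphism
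$$\bigoplus_i\mathbb Z[G/\langle A_i\rangle]\xrightarrow{\ \cong\ }R/[R,R],\qquad g\langle A_i\rangle\mapsto gA_i^ng^{-1}.\tag{5}$$
* **Stallings** [St]. A product of two contractible open PL manifolds of positive dimension is homeomorphic to Euclidean space if its dimension is at least five.

Let $H$ be an orientable three-dimensional handlebody of genus $m$, and put $M=H\times\mathbb R$. Then $\pi_1M=F$, and $\pi_1(\partial H)\to F$ is onto. By general position, we can represent the conjugacy class of $A_i$ by an embedded circle $c_i$ in the 3-manifold $\partial H\times(i,i+1)$. Choose a closed tubular neighbourhood $c_i\times D^2$ in the same set. These solid tori form a disjoint, locally finite family in $\partial M$.

Let $\widetilde M$ be the cover of $M$ with fundamental group $R$. The group $G$ acts freely on it. The components of the preimage of $c_i\times D^2$ are solid tori $S^1\times D^2$, indexed by $G/\langle A_i\rangle$. The stabilizer of each component is cyclic of order $n$ and acts by rotating the first factor.

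Attach a 2-handle $D^2\times D^2$ along every component. Extend the action by letting the stabilizer rotate the first disc. In other words, for each $i$ we attach
$$G\times_{\langle A_i\rangle}(D^2\times D^2).$$
The attaching regions are locally finite. So the result $Y$ is a 4-manifold with boundary, which is smoothable and hence admits a PL structure. The group $G$ acts faithfully on $Y$.

The attaching circles represent all $F$-conjugates of the relators, up to conjugacy in $R$. Hence $Y$ is simply connected. Since $\widetilde M$ is homotopy equivalent to a graph, $Y$ is homotopy equivalent to a 2-complex, and
$$H_2(Y)=\ker\bigl(H_2(Y,\widetilde M)\to H_1(\widetilde M)\bigr).$$
The map on the right is (5), so $H_2(Y)=0$. Thus $Y$ is contractible, and so is its interior.

By Stallings' theorem, $\operatorname{int}Y\times\mathbb R$ is homeomorphic to $\mathbb R^5$. So $G$ acts faithfully on $\mathbb R^5$. The action extends to the one-point compactification $S^5$, fixing $\infty$.

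Repeated suspension gives faithful actions on $S^d$ for all $d\ge6$. Each of these fixes an arc pointwise, and so preserves a non-atomic probability measure. ∎
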